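\documentclass{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{a4wide}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{theorem}{section}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\dv}{div}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cZ}{\mathcal{Z}}

\begin{document}

\title{Discrete groups as automorphism groups of smooth projective varieties and of their Albanese varieties}
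\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The groups of automorphisms that a smooth complex projective variety can induce on its Albanese variety are exactly the recursively enumerable ones. By contrast, some finitely presented subgroups of $\GL_n(\Z)$ are not the automorphism group of any smooth projective variety, and no algorithm recognizes the finitely generated subgroups that are.
\end{abstract}

\section{Introduction}

This paper studies which infinite discrete groups arise from the automorphisms of a complex projective variety $X$. We write $\Aut^\circ(X)$ for the neutral component of $\Aut(X)$ and $\pi_0\Aut(X)$ for the group of components. For an abelian variety $A$, we write $\Aut_0(A)$ for the group of automorphisms of $A$ as an algebraic group. It is a finitely generated group of integral matrices \cite{BHC}, and a subgroup is called \emph{recursively enumerable} if some algorithm lists its elements. Every finitely generated subgroup has this property.

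Our main result (Theorem \ref{thm:Albanese}) is that \emph{a subgroup $\Gamma$ of $\Aut_0(A)$ is the image of $\Aut(X)$, for some smooth projective $X$ with Albanese variety $A$, if and only if $\Gamma$ is recursively enumerable}. The groups induced by $\Aut(X)$ on $H^1(X,\Z)$ are therefore, up to isomorphism, exactly the recursively enumerable subgroups of the groups $\GL_n(\Z)$.

We also consider the full automorphism group. If $\rho$ is any linear representation of a product of finitely generated free groups, then the inverse image under $\rho$ of any algebraic subgroup is the automorphism group of a simply connected smooth projective variety (Theorem \ref{thm:Realization}). In the other direction, $\pi_0\Aut(X)$ embeds in some $\GL_n(\Z)$ modulo a finite subgroup, but this condition is not sufficient: there is a finitely presented subgroup of $\GL_n(\Z)$ that is not isomorphic to $\pi_0\Aut(X)$ for any normal projective $X$ (Corollary \ref{cor:FinitelyPresented}). We do not characterize the abstract groups $\Aut(X)$, and we show that no algorithmic characterization exists, already for finitely generated subgroups of $\GL_4(\Z)$ (Corollary \ref{cor:Undecidable}).

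\medskip

Lombardo and Maffei \cite{LM}, in response to a question of Brion, proved that $A$ is the automorphism group of a smooth projective variety exactly when $\Aut_0(A)$ is finite. Blanc and Brion \cite{BB} extended this to all characteristics, and Florence \cite{Fl} realized all linear algebraic groups. Less is known about the discrete part. It is arithmetic for almost homogeneous varieties \cite{Br}, and it need not be finitely generated \cite{Le,DO,DOYZ}.

The new geometric ingredient here is that \emph{every} linear representation of $\Z/2*\Z/2*\Z/2$ occurs, at a fixed point, in an equivariant vector bundle on one rational surface, in such a way that the same bundle carries the trivial representation at a second fixed point (Proposition \ref{prop:Bundle}). The surface is built from the cubic involutions studied by Blanc \cite{Bl}. Passing to stabilizers by blowing up in a product is an idea of Lesieutre \cite{Le}, and an auxiliary surface with no automorphisms and no $1$-forms already appears in \cite{LM}. The group theory comes from Higman \cite{Hi} and Mihailova \cite{Mi}, and from the fibre products of \cite{PT,BL,BG,Bd}. A different link between automorphisms and undecidability was found by Poonen \cite{Po}.

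\section{Groups that cannot be realized}

Both obstructions in this section come from computability. We use that the algebraic closure of a finitely generated field has effective arithmetic, and that first-order statements about $\C$ with parameters in a fixed finitely generated field are decidable, by elimination of quantifiers. We also use that, for $X$ normal and projective, a closed subset of $X\times X$ is the graph of an automorphism if and only if both of its projections are bijective.

\begin{proposition}\label{prop:Necessary}
Let $X$ be a smooth projective variety with Albanese variety $A$. The image of $\Aut(X)$ in $\Aut_0(A)$ is recursively enumerable.
\end{proposition}

\begin{proof}
The group $\Aut_0(A)$ acts faithfully on $H^0(A,\Omega^1)=H^0(X,\Omega^1)$. Fix a basis of this space and a finite set of generators of $\Aut_0(A)$. Let $k\subset\C$ be the algebraic closure of a finitely generated field over which $X$, the basis and the matrices of the generators are defined. Every component of $\Aut(X)$ contains a $k$-point, and $\Aut^\circ(X)$ acts trivially on $1$-forms. Run through the closed subsets of $X\times X$ defined over $k$, keep those that are graphs of automorphisms, and compute the matrices of these automorphisms on $1$-forms. For each matrix, search for a word in the generators that gives it, and output that word.
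\end{proof}

For a surjection of groups $\pi:G\to Q$ consider the fibre product
\[
P(\pi)=\{(a,b)\in G\times G:\pi(a)=\pi(b)\}.
\]
If $G$ is generated by a finite set of elements $x$, and $\ker\pi$ is normally generated by a finite set of elements $r$, then $P(\pi)$ is generated by the pairs $(x,x)$ and $(r,1)$ \cite{Mi}.

\begin{theorem}\label{thm:Obstruction}
Let $Q$ be a finitely presented group with unsolvable word problem, no nontrivial finite quotients, and $H_2(Q,\Z)=0$. Let $\pi:G\to Q$ be a surjection from a torsion-free hyperbolic group, for instance a finitely generated free group. Then $P(\pi)$ is not isomorphic to $\pi_0\Aut(X)$ for any normal projective variety $X$.
\end{theorem}

We need the following result. Its first assertion is the criterion of Platonov and Tavgen' \cite{PT}, in the form of \cite[Theorem 5.1]{BG}. The second follows from the first by Grothendieck's theorem \cite[Th\'eor\`eme 1.2]{Gr}.

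\begin{theorem}\label{thm:Extension}
Let $\pi:G\to Q$ be a surjection, where $G$ is finitely generated and $Q$ is finitely presented, has no nontrivial finite quotients, and satisfies $H_2(Q,\Z)=0$. The inclusion $P(\pi)\subset G\times G$ induces an isomorphism of profinite completions. Every homomorphism $P(\pi)\to\GL_n(\Z)$ extends to $G\times G$.
\end{theorem}

Let $N^1(X)$ be the lattice of line bundles on $X$ modulo numerical equivalence. Automorphisms whose graphs have bounded degree lie in finitely many components of $\Aut(X)$, and in particular $\pi_0\Aut(X)$ acts on $N^1(X)$ with finite kernel (see \cite[Lemma 2.2]{Br} and its proof). The next lemma is in the spirit of the bounded-degree algorithms of \cite{Tr,Ya}.

\begin{lemma}\label{lemma:Recursive}
Let $X$ be a normal projective variety with $\pi_0\Aut(X)$ finitely generated. There is an algorithm that decides whether a given element of $\GL(N^1(X))$ is induced by an automorphism of $X$.
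\end{lemma}

\begin{proof}
Fix the following finite data: a very ample class $H$ and the resulting Segre embedding of $X\times X$; the intersection form on $N^1(X)$; the variety $\Aut^\circ(X)$ with its action on $X$; and automorphisms generating $\pi_0\Aut(X)$, with their matrices on $N^1(X)$.

Given $g\in\GL(N^1(X))$, compute $\delta=(H+gH)^{\dim X}$. If $f^*=g$, then the graph of $f$ has degree $\delta$. So we may assume $\delta>0$, and any such $f$ belongs to the set $\mathcal{A}_\delta$ of automorphisms whose graph is the common zero set of some forms of degree $\delta$. By B\'ezout's theorem the graphs in $\mathcal A_\delta$ have bounded degree. Hence there are words $w_1,\dots,w_s$ in the generators with
\[
\mathcal{A}_\delta\subset w_1\Aut^\circ(X)\cup\dots\cup w_s\Aut^\circ(X).
\]
For given $w_1,\dots,w_s$ this inclusion is a first-order statement with parameters in a fixed finitely generated field. We can therefore find such words by testing all finite lists in turn. Then $g$ is induced by an automorphism if and only if $g=w_i^*$ for some $i$.
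\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Obstruction}]
Suppose that $P=P(\pi)$ is isomorphic to $\pi_0\Aut(X)$. As $P$ is torsion-free, its action on $N^1(X)$ is faithful. By Theorem \ref{thm:Extension} this action extends to $\rho:G\times G\to\GL(N^1(X))$.

We claim that $\rho$ is injective. Let $N=\ker\pi$. The normal subgroups $\ker\rho$ and $N\times N\subset P$ intersect trivially, so they commute. Since $Q$ has unsolvable word problem, $G$ is not cyclic and $N\neq1$. A nontrivial normal subgroup of a non-cyclic torsion-free hyperbolic group has trivial centralizer, and the claim follows.

Thus $w\in G$ satisfies $\pi(w)=1$ if and only if $\rho(w,1)\in\rho(P)$. By Lemma \ref{lemma:Recursive} this solves the word problem of $Q$, a contradiction.
\end{proof}

Groups $Q$ as above are provided by Bridson \cite[Theorem 3.1]{Bd}:

\begin{theorem}\label{thm:Bridson}
There is a recursive sequence of finite presentations, on a fixed set of generators, of groups $Q_n$ with the following properties. Each $Q_n$ has a compact classifying space, has no nontrivial finite quotients, and satisfies $H_2(Q_n,\Z)=0$. Each $Q_n$ is either trivial or has unsolvable word problem, and no algorithm decides which $Q_n$ are trivial.
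\end{theorem}

\begin{corollary}\label{cor:FinitelyPresented}
For some $n$, the group $\GL_n(\Z)$ has a finitely presented torsion-free subgroup that is not isomorphic to $\pi_0\Aut(X)$ for any normal projective variety $X$.
\end{corollary}

\begin{proof}
Let $Q$ be a nontrivial group from Theorem \ref{thm:Bridson}. Rips' construction \cite{Ri} gives a surjection $\pi:G\to Q$ with finitely generated kernel, where $G$ is a torsion-free, finitely presented $C'(1/6)$ group. Such a group is hyperbolic and is linear over $\Z$ \cite{Wi,Ag,HW}, so $P(\pi)$ is linear over $\Z$. Since $\ker\pi$ is finitely generated, $G$ is finitely presented and $Q$ is of type $F_3$, the 1-2-3 theorem \cite{BBMS} shows that $P(\pi)$ is finitely presented. Now apply Theorem \ref{thm:Obstruction}.
\end{proof}

\section{Groups that can be realized}

\begin{definition}
A subgroup $\Delta$ of a group $\Lambda$ is \emph{linearly closed} if $\Delta=\rho^{-1}(K)$ for some finite-dimensional complex representation $\rho:\Lambda\to\GL(V)$ and some Zariski closed subgroup $K\subset\GL(V)$.
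\end{definition}

For example, the equalizer of two homomorphisms from $\Lambda$ to a subgroup of $\GL_n(\C)$ is linearly closed. We shall prove:

\begin{theorem}\label{thm:Realization}
Let $F,F_1,\dots,F_m$ be finitely generated free groups.
\begin{enumerate}
\item Every linearly closed subgroup of $F_1\times\dots\times F_m$ is the automorphism group of a simply connected smooth projective variety.
\item Let $\Delta\subset F$ be linearly closed, let $A$ be an abelian variety, and let $\varphi:F\to\Aut_0(A)$ be any homomorphism. There is a smooth projective variety $X$ with $\Aut(X)=\Delta$ and $\Alb(X)=A$, such that $\Delta$ acts on $\Alb(X)$ through $\varphi$.
\end{enumerate}
\end{theorem}

We first draw the consequences announced in the introduction.

\begin{theorem}\label{thm:Albanese}
Let $A$ be an abelian variety and $\Gamma$ a subgroup of $\Aut_0(A)$. The following are equivalent:
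\begin{enumerate}
\item there is a smooth projective variety $X$ with $\Alb(X)=A$ such that $\Gamma$ is the image of $\Aut(X)$ in $\Aut_0(A)$;
\item $\Gamma$ is recursively enumerable.
\end{enumerate}
When they hold, $X$ can be chosen so that $\Aut(X)$ is a free group, finitely generated if $\Gamma$ is.
\end{theorem}

\begin{proof}
Proposition \ref{prop:Necessary} shows that (1) implies (2). If $\Gamma$ is finitely generated, apply Theorem \ref{thm:Realization}(2) with $\Delta=F$ and $\varphi$ a surjection onto $\Gamma$.

In general, let $\psi:F_0\to\Aut_0(A)$ be a surjection from a free group of finite rank, and put $\widetilde\Gamma=\psi^{-1}(\Gamma)$. The HNN extension
\[
\langle F_0,t\mid twt^{-1}=w\ \text{ for }w\in\widetilde\Gamma\rangle
\]
is finitely generated and recursively presented. By Britton's lemma, the elements of $F_0$ that commute with $t$ are exactly those of $\widetilde\Gamma$. By Higman's theorem \cite{Hi} this group embeds in a finitely presented group $Q$. Choose a finite presentation of $Q$ whose generators include $t$ and a basis of $F_0$. It gives a surjection $\pi:F_1\to Q$, where $F_1$ is free, contains $t$, and has $F_0$ as a free factor. Let $r:F_1\to F_0$ be a retraction.

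Since $P(\pi)$ is finitely generated, there is a surjection $(\mu,\nu):F\to P(\pi)$ with $F$ free of finite rank. Set
\[
\Delta=\{x\in F:\ \mu(x)=r(\mu(x))\ \text{ and }\ \nu(x)=t\mu(x)t^{-1}\}.
\]
This is the equalizer of two homomorphisms from $F$ to the linear group $F_1\times F_1$, so it is linearly closed. Moreover
\[
\mu(\Delta)=\{w\in F_0:(w,twt^{-1})\in P(\pi)\}=\widetilde\Gamma.
\]
Hence $\varphi=\psi\circ r\circ\mu$ maps $\Delta$ onto $\Gamma$, and Theorem \ref{thm:Realization}(2) applies.
\end{proof}

Taking for $A$ the $n$-th power of an elliptic curve, we obtain the description of the groups induced on $H^1(X,\Z)$. In particular, Mihailova's subgroups of $\GL_4(\Z)$ \cite{Mi} give varieties $X$, with $\Aut(X)$ finitely generated, for which no algorithm decides whether an automorphism of $\Alb(X)$ comes from $X$. Lemma \ref{lemma:Recursive} shows that this cannot happen on $N^1(X)$.

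\begin{corollary}\label{cor:Undecidable}
If $\pi:F\to Q$ is a surjection from a finitely generated free group onto a subgroup of $\GL_n(\C)$, then $P(\pi)$ is the automorphism group of a smooth projective variety. There is no algorithm that decides, given finitely many elements of $\GL_4(\Z)$, whether the group they generate is isomorphic to the automorphism group of a smooth projective variety.
\end{corollary}

\begin{proof}
The group $P(\pi)$ is an equalizer, so the first claim follows from Theorem \ref{thm:Realization}(1). For the second, let $\pi_n:F\to Q_n$ be given by Theorem \ref{thm:Bridson}, and fix an embedding $F\times F\subset\GL_4(\Z)$. Generators of $P(\pi_n)$ can be computed from $n$. If $Q_n$ is trivial, then $P(\pi_n)$ is realized, by the first claim. Otherwise it is not, by Theorem \ref{thm:Obstruction}; note that a countable automorphism group has trivial neutral component.
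\end{proof}

\subsection{Construction of the examples}

Let $W=\langle s_1\rangle*\langle s_2\rangle*\langle s_3\rangle$ be the free product of three groups of order $2$. Let $W_0$ be the kernel of $W\to(\Z/2)^3$, a free group of rank $5$. Everything is built on the following surface, which is constructed in \S\ref{sect:Surface}. By an \emph{exceptional curve} of $S$ we mean a curve contracted by the given map $S\to\PP^2$.

\begin{theorem}\label{thm:Surface}
There exist a blow-up $S$ of $\PP^2$ at $30$ distinct points, a faithful action of $W$ on $S$, points $c,q\in S$ fixed by $W$ and lying on no exceptional curve, six distinct exceptional curves $E_j^{\pm}$, and rational functions $\chi_j$ $(j=1,2,3)$, with the following properties. Put $\alpha_j=E_j^+-E_j^-$.
\begin{enumerate}
\item[(a)] $\dv\chi_j=s_j^*\alpha_j-\alpha_j$ and $\chi_j\cdot s_j^*\chi_j=1$.
\item[(b)] For $i\neq j$, the involution $s_j$ preserves each of $E_i^+$ and $E_i^-$, and $\chi_j$ equals $1$ along them.
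\item[(c)] $\chi_j(c)=1$ and $\chi_j(q)=-1$.
\item[(d)] There are line bundles $L_1,\dots,L_l$ on $S$ such that
\[
W_0=\{g\in\Aut(S):g(c)=c\text{ and }g^*L_i\cong L_i\text{ for all }i\}.
\]
\end{enumerate}
\end{theorem}

\subsubsection{An equivariant vector bundle on $S$}

\begin{proposition}\label{prop:Bundle}
Let $\rho:W\to\GL(V)$ be any finite-dimensional representation. There is a $W$-equivariant vector bundle $\cE$ on $S$ such that $W$ acts through $\rho$ on the fibre $\cE_q=V$ and trivially on the fibre $\cE_c$. Every endomorphism of $\cE$ is determined by its value at $c$.
\end{proposition}

\begin{proof}
Let $V=V_j^+\oplus V_j^-$ be the decomposition into eigenspaces of $\rho(s_j)$. Define a locally free subsheaf $\cE$ of $V\otimes\C(S)$ as follows. Away from the six disjoint curves $E_j^\pm$ it is $V\otimes\cO_S$, and near $E_j^+\cup E_j^-$ it is
\[
\cE_j=V_j^+\otimes\cO_S\ \oplus\ V_j^-\otimes\cO_S(\alpha_j).
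\]
Let $g_j\in\GL(V\otimes\C(S))$ act by $1$ on $V_j^+$ and by $\chi_j$ on $V_j^-$, and put
\[
T_j(v)=g_j\cdot s_j^*v\qquad\text{for }v\in V\otimes\C(S).
\]
By (a), $T_j$ is an involution, and it preserves $\cE_j$ on all of $S$. Indeed, for a rational function $h$ we have $\dv(\chi_j\,s_j^*h)+\alpha_j=s_j^*(\dv h+\alpha_j)$.

We check that $T_j$ preserves $\cE$. The sheaves $\cE$ and $\cE_j$ agree outside the $s_j$-stable curves $E_i^\pm$ with $i\ne j$, so it is enough to work near these curves. Near $E=E_i^-$, the sheaf $\cE$ consists of the sections of $V\otimes\cO_S$ whose restriction to $E$ lies in $V_i^+\otimes\cO_E$. Near $E=E_i^+$, it consists of the sections of $V\otimes\cO_S(E)$ whose restriction to $E$ lies in $V_i^-\otimes\cO_S(E)|_E$. Both conditions are preserved by $s_j^*$, because $s_j(E)=E$. They are preserved by $g_j$, because by (b) the matrix $g_j$ is regular near $E$ and is the identity along $E$.

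The only relations in $W$ are $s_j^2=1$, so the $T_j$ make $\cE$ a $W$-equivariant bundle. By (c) we have $g_j(q)=\rho(s_j)$ and $g_j(c)=1$. Finally, the complement of the exceptional curves is $\PP^2$ minus a finite set, and $\cE$ is trivial there. So an endomorphism of $\cE$ is given by a constant matrix.
\end{proof}

\subsubsection{Marked varieties}

A \emph{marked variety} is a smooth projective variety $Y$ with a finite collection $\cZ$ of nonempty closed subsets. We write $\Aut(Y,\cZ)$ for the group of automorphisms that preserve each member of $\cZ$. Projective bundles parametrize lines. We shall use the rigidity lemma in the following form: if a morphism from a product of projective varieties, or from a projective bundle, to a projective variety contracts one fibre of the projection, then it factors through that projection.

\begin{proposition}\label{prop:Block}
Let $F$ be a finitely generated free group and $\rho:F\to\GL(V)$ a finite-dimensional representation. There is a rational marked variety $(Y,\cZ)$ with $\Aut(Y,\cZ)=F$ that contains an $F$-stable copy of $\PP(\C\oplus V)$, on which $F$ acts through $1\oplus\rho$.
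\end{proposition}

\begin{proof}
Embed $F$ as a free factor in a subgroup $F'$ of finite index in $W_0$. Let $r:F'\to F$ be a retraction and $\iota:F'\to\GL_2(\C)$ a faithful representation. Let $F'$ act on $V'=V\oplus\C^2\oplus\C^2$ by $(\rho\circ r)\oplus\iota\oplus(\iota\circ r)$, and let $\widetilde V\supset V'$ be the induced representation of $W$. The stabilizer of $D=\{(0,x,x)\}\subset V'$ in $W$ is $F$. Indeed, an element outside $F'$ moves $V'$ to a different summand of $\widetilde V$, while $w\in F'$ preserves $D$ exactly when $w=r(w)$.

Let $\cE$ be the bundle attached to $\widetilde V$ by Proposition \ref{prop:Bundle}, and set
\[
\cF=\cO_S\oplus\cE\oplus L_1\oplus\dots\oplus L_l,\qquad Y=\PP(\cF).
\]
Each $w\in W_0$ has a unique lift to $L_i$ that is the identity on the fibre at $c$. Thus $W_0$ acts on $\cF$, trivially on $\cF_c$, and so it acts faithfully on $Y$. Mark the fibre $\PP(\cF_c)$, each point of a projective frame in this fibre, and the projectivization of each displayed summand of $\cF$. These markings are preserved by $W_0$.

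Conversely, let $h\in\Aut(Y)$ preserve them. By rigidity $h$ covers an automorphism $g$ of $S$ with $g(c)=c$. It is then induced by an isomorphism $\cF\otimes N\to g^*\cF$, for some line bundle $N$, which respects the summands. The summand $\cO_S$ shows that $N$ is trivial, and then $g^*L_i\cong L_i$ for all $i$. So $g\in W_0$ by Theorem \ref{thm:Surface}(d), and we may assume $g=1$. Now $h$ comes from an automorphism of $\cF$ that preserves the summands and is a scalar at $c$. By Proposition \ref{prop:Bundle} it is a scalar everywhere, so $h=1$.

The markings therefore cut out exactly $W_0$. Adding the marking $\PP(D)\subset\PP(\cF_q)$ cuts this group down to $F$. The required subspace is $\PP(\C\oplus V)\subset\PP(\cF_q)$, where $\C$ is the fibre of $\cO_S$.
\end{proof}

\begin{lemma}\label{lemma:AbelianBlock}
Let $A\ne0$ be an abelian variety with tangent space $T$ at the origin. There is a marked variety $(Y,\cZ)$, birational to $A\times\PP^1$, with $\Aut(Y,\cZ)=\Aut_0(A)$. It contains a stable copy of $\PP(\C\oplus T)$, on which $g\in\Aut_0(A)$ acts through $1\oplus dg$.
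\end{lemma}

\begin{proof}
Blow up $A\times\PP^1$ at $(0,0)$. Mark the exceptional divisor $\PP(\C\oplus T)$ and the strict transforms of $A\times\{0\}$, $A\times\{1\}$ and $A\times\{\infty\}$. An automorphism that preserves the markings descends to $A\times\PP^1$ and fixes $(0,0)$. It covers an element of $\Aut_0(A)$, and it is the identity in the $\PP^1$-direction because it preserves the three sections. The converse is clear.
\end{proof}

\begin{lemma}\label{lemma:Products}
Let $(Y_i,\cZ_i)$ be finitely many marked varieties, and suppose that $G_i=\Aut(Y_i,\cZ_i)$ fixes a point $y_i\in Y_i$. Then $\prod Y_i$ has a marking with automorphism group $\prod G_i$.
\end{lemma}

\begin{proof}
Mark the inverse images of $y_i$ and of the members of $\cZ_i$ under the projections. By rigidity, an automorphism that preserves the fibre over $y_i$ descends to $Y_i$. So any automorphism that preserves the markings is a product of elements of the $G_i$.
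\end{proof}

The lemma applies to the varieties of Proposition \ref{prop:Block} and Lemma \ref{lemma:AbelianBlock}, since the point $[1:0]$ of the distinguished projective space is fixed.

\subsection{Determination of $\Aut(X)$}

\subsubsection{Removing the markings}

Fix a smooth surface $R\subset\PP^3$ that has no nontrivial automorphisms and admits no nonconstant holomorphic map from $\C$. Such surfaces exist: there are smooth hyperbolic surfaces of degree $50$ \cite{BrG}, hyperbolicity is open in the classical topology \cite{Bro}, and a generic surface of this degree has no automorphisms \cite{MM}. The surface $R$ is simply connected. Its canonical bundle is ample, so it has no nontrivial birational automorphisms either.

\begin{lemma}\label{lemma:Unmarking}
Let $(Y,\cZ)$ be a marked variety, with $Y$ birational to $A\times\PP^N$ for some abelian variety $A$ (possibly zero). There are a smooth projective variety $X$ and a birational morphism $b:X\to Y\times R$ such that the automorphisms of $X$ are exactly the lifts of the maps $h\times\mathrm{id}_R$ with $h\in\Aut(Y,\cZ)$.
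\end{lemma}

\begin{proof}
Write $\cZ=\{Z_1,\dots,Z_n\}$ and choose distinct points $r_1,\dots,r_n\in R$. Blow up $Y\times R$ along the reduced subscheme $Z=\bigcup Z_i\times\{r_i\}$, and let $X$ be the functorial resolution of the result \cite[Theorem 3.36]{Ko}. Every $h\in\Aut(Y,\cZ)$ lifts to $X$. Since $Z$ has codimension at least $2$, the locus over which $b$ is not an isomorphism is exactly $Z$.

Let $f\in\Aut(X)$ and put $R'=R\setminus\{r_1,\dots,r_n\}$. A rational map $A\times\PP^N\dashrightarrow R$ is a morphism, because $R$ contains no rational curves, and it is then constant by hyperbolicity. So every morphism $Y\to R$ is constant. Hence $f$ and $f^{-1}$ send the fibres of $X\to R$ over $R'$ into fibres. They induce birational automorphisms of $R$, which must be trivial.

Thus $f$ restricts to an automorphism of $Y\times R'$ over $R'$. This is a morphism from $R'$ to a coset of $\Aut^\circ(Y)$. There are no nonconstant maps from $R'$ to abelian varieties or to affine varieties, so by Chevalley's structure theorem this morphism is constant. We conclude that $b\circ f=(h\times\mathrm{id}_R)\circ b$ for some $h\in\Aut(Y)$. Then $h\times\mathrm{id}_R$ preserves $Z$, that is, $h\in\Aut(Y,\cZ)$.
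\end{proof}

\subsubsection{Proof of Theorem \ref{thm:Realization}}

(1) Let $\Delta=\rho^{-1}(K)$ with $\rho:\prod F_i\to\GL(V)$, and let $G_i$ be the Zariski closure of $\rho(F_i)$. The groups $G_i$ commute with one another, so
\[
\widetilde K=\{(a_1,\dots,a_m)\in G_1\times\dots\times G_m:\ a_1\cdots a_m\in K\}
\]
is a closed subgroup of $\GL(V)^m$. Apply Proposition \ref{prop:Block} to the action of each $F_i$ on $\End(V)$ by left multiplication. By Lemma \ref{lemma:Products}, the product $Y$ of the resulting varieties has a marking with automorphism group $\prod F_i$. It contains $\PP(\C\oplus\End V)^m$, in which $\GL(V)^m$ is a stable open subset.

Add as a further marking the closure of $\widetilde K$ in $\PP(\C\oplus\End V)^m$. An element $(w_1,\dots,w_m)$ preserves it if and only if $(\rho(w_1),\dots,\rho(w_m))\in\widetilde K$, that is, if and only if it lies in $\Delta$. Lemma \ref{lemma:Unmarking} now gives $X$ with $\Aut(X)=\Delta$. As $Y$ is rational and $X$ is birational to $Y\times R$, the variety $X$ is simply connected.

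(2) We may assume $A\neq0$. Write $\Delta=\rho^{-1}(K)$ with $\rho:F\to\GL(V)$. Let $F$ act on $\End(V)\oplus T$ by left multiplication on the first summand and by $d\varphi$ on the second, and let $Y_1$ be given by Proposition \ref{prop:Block}. Let $Y_2$ be given by Lemma \ref{lemma:AbelianBlock}. Then $Y=Y_1\times Y_2$ has a marking with automorphism group $F\times\Aut_0(A)$. Add two markings:
\begin{itemize}
\item $\overline K\times Y_2$, where $\overline K$ is the closure of $K$ in $\PP(\C\oplus\End V)\subset Y_1$;
\item the diagonal of $\PP(\C\oplus T)\times\PP(\C\oplus T)\subset Y_1\times Y_2$.
\end{itemize}
A pair $(w,g)$ preserves the first if and only if $w\in\Delta$. It preserves the second if and only if $d\varphi(w)=dg$, that is, $g=\varphi(w)$. Lemma \ref{lemma:Unmarking} gives $X$ with $\Aut(X)=\Delta$. Since $Y_1$ is rational and $R$ is simply connected, $\Alb(X)=\Alb(Y_2)=A$, and $\Delta$ acts on it through $\varphi$. \qed

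\subsection{A rational surface with three involutions}\label{sect:Surface}

It remains to prove Theorem \ref{thm:Surface}. Let $C\subset\PP^2$ be a smooth cubic, with equation $\Phi(x,x,x)=0$ for a symmetric trilinear form $\Phi$. Take a flex as the origin of the group law, so that the tangent to $C$ at $t$ meets $C$ again at $-2t$.

For $p\in C$, let $\sigma_p$ be the birational involution of $\PP^2$ that preserves the general line through $p$ and fixes its two other points of intersection with $C$. In homogeneous coordinates,
\begin{equation}\label{eq:sigma}
\sigma_p(x)=3\Phi(p,x,x)\,x-2\Phi(x,x,x)\,p.
\end{equation}
We recall the following facts from \cite[\S3 and \S6]{Bl}. If $p$ is not a flex, the base points of $\sigma_p$ are the five points of
\[
B(p)=\{p\}\cup\{t\in C:-2t=p\}.
\]
Blow up any finite subset of $C$ containing $B(p)$. Write $E_x$ for the exceptional curve over $x$, and $H$ for the class of a line. Then $\sigma_p$ lifts to an automorphism that fixes the strict transform of $C$ pointwise and preserves $E_x$ for $x\notin B(p)$. For $t\in B(p)\setminus\{p\}$ it exchanges $E_t$ with the strict transform of the tangent line at $t$, and
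\begin{equation}\label{eq:action}
\sigma_p^*H=3H-2E_p-\sum_{t\in B(p)\setminus\{p\}}E_t,\qquad
\sigma_p^*(H-E_p)=H-E_p,\qquad \sigma_p^*E_t=H-E_p-E_t.
\end{equation}

The proof has three steps. We choose six centres $p$ adapted to a general point $q$, then define the involutions and the functions, and finally determine the automorphisms of $S$ that occur in (d).

\subsubsection{Step 1: choice of the points}

Let $q\in\PP^2$ be general. Its polar conic $\Phi(q,x,x)=0$ is smooth and meets $C$ transversally at the six points $t$ whose tangent passes through $q$; none of them is a flex. The tangent to the conic at $t$ is the line
\[
\tau_t=\{x:\Phi(q,t,x)=0\}.
\]
It is transversal to $C$ at $t$, so it meets $C$ in one or two further points. Let $p'$ be one of them and put $p=-2t$. Then $\Phi(t,t,p')\neq0$, and $q$ is the unique point $y$ of the line through $t$ and $p$ with $\Phi(y,t,p')=0$. Hence, in homogeneous coordinates,
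\begin{equation}\label{eq:q}
q=\Phi(p,t,p')\,t-\Phi(t,t,p')\,p.
\end{equation}
Choose three of the six points, say $t_1,t_2,t_3$. Put $p_j=-2t_j$, and choose $p_j'\in(\tau_{t_j}\cap C)\setminus\{t_j\}$.

\begin{lemma}\label{lemma:Distinct}
For general $q$, the six sets $B(p_j)$, $B(p_j')$ have five elements each and are pairwise disjoint.
\end{lemma}

\begin{proof}
We must exclude the relation $a=b$ between two of the six centres, and the relation $a=-2b$ between two possibly equal ones. Relations involving a single index $j$ confine $(t_j,p_j')$ to a curve in $C\times C$. By \eqref{eq:q} this pair determines $q$, so a general $q$ avoids them.

Now consider two different points $t,\tilde t$ among the six. Say that $-2t$ is \emph{of the first kind} for $t$, and that the points of $(\tau_t\cap C)\setminus\{t\}$ are \emph{of the second kind} for $t$. Fix one of the two relations, and fix a kind for $a$ and a kind for $b$. The pair $(t,\tilde t)$ determines $q$, as the intersection of the two tangents, and a general pair in $C\times C$ arises in this way. The pairs for which the relation holds, for some $a$ of the chosen kind for $t$ and some $b$ of the chosen kind for $\tilde t$, form a constructible subset of $C\times C$. It suffices to show that this subset is not dense.

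If it were dense, then for general $q$ it would contain all ordered pairs of distinct points among the six. Fix $\tilde t$. There are at most two possibilities for $b$, and hence for $a$. A given point $a$ is of the first kind for at most one $t$, since $2t\neq2t'$ for a general pair $(t,t')$. It is of the second kind for at most two $t$, since at most two tangents to a smooth conic pass through $a$. So the relation holds for at most four points $t$, whereas there are five points $t\neq\tilde t$.
\end{proof}

Let $S$ be the blow-up of $\PP^2$ at these $30$ points. We keep the names $C$ and $q$ on $S$. Let $c\in C$ be a point that lies on no exceptional curve and is fixed by no nontrivial projective automorphism of the cubic.

\subsubsection{Step 2: the involutions $s_j$ and the functions $\chi_j$}

Write $\sigma_j=\sigma_{p_j}$ and $\sigma_j'=\sigma_{p_j'}$, and let $W$ act on $S$ by
\[
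s_j=\sigma_j\sigma_j'\sigma_j.
\]
Each $s_j$ fixes $C$ pointwise. Choose $t_j^*\in B(p_j)\setminus\{p_j,t_j\}$, and put $E_j^+=E_{t_j}$ and $E_j^-=E_{t_j^*}$. Let $f_j$ be the quotient of linear forms defining the tangents to $C$ at $t_j$ and at $t_j^*$. These lines meet $C$ only at $p_j$ and at their points of tangency, so on $S$ we have
\[
\dv f_j=\alpha_j+\sigma_j^*\alpha_j.
\]
Define $\chi_j=s_j^*f_j/f_j$. Since $\sigma_j'$ preserves the divisor $\alpha_j$, the involution $s_j$ preserves the divisor $\sigma_j^*\alpha_j$. Hence $\dv\chi_j=s_j^*\alpha_j-\alpha_j$, and (a) follows.

As $s_j$ fixes $C$ pointwise, $\chi_j$ restricts to the constant $1$ on $C$. The divisor of $\chi_j$ meets $C$ only on $E_j^\pm$, so $\chi_j(c)=1$. For $i\neq j$, both $\sigma_j$ and $\sigma_j'$ preserve $E_i^\pm$, so this curve is disjoint from $\dv\chi_j$. Therefore $\chi_j$ is constant on it, with value $1$ because the curve meets $C$. This proves (b).

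Finally we look at $q$. On $\PP^2$, the involution $\sigma_j'$ is regular at $t_j$, fixes $C$ pointwise, and preserves the line $\tau_{t_j}$, which passes through $p_j'$. So its differential at $t_j$ is $1$ along $C$ and $-1$ along $\tau_{t_j}$. Let $q_j\in E_{t_j}$ be the point given by the direction of $\tau_{t_j}$. Then $\sigma_j'$ fixes $q_j$, with differential $-\mathrm{id}$.

Substituting $x=t+\varepsilon p'$ in \eqref{eq:sigma}, with $p=-2t$, gives
\[
\sigma_p(t+\varepsilon p')=6\varepsilon\bigl(\Phi(p,t,p')\,t-\Phi(t,t,p')\,p\bigr)+O(\varepsilon^2).
\]
By \eqref{eq:q} this says that $\sigma_j(q_j)=q$. Hence $s_j$ fixes $q$, with differential $-\mathrm{id}$. Near $q$, the function $\chi_j$ is a unit and $f_j$ is a local equation of the tangent line at $t_j$. Differentiating $s_j^*f_j=\chi_jf_j$ at $q$ gives $\chi_j(q)=-1$, which completes the proof of (c).

\subsubsection{Step 3: determination of $W_0$ inside $\Aut(S)$}

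We work in $\Pic(S)\otimes\mathbb{Q}$. For each of the six centres $p$, set
\[
e_p=H-E_p-\tfrac12\sum_{t\in B(p)\setminus\{p\}}E_t,
\]
and let $M_p$ be the span of the differences $E_t-E_{t'}$ with $t,t'\in B(p)\setminus\{p\}$. We have $e_p^2=-1$, $e_p\cdot H=1$, and $e_p\cdot e_{\tilde p}=1$ for $p\ne\tilde p$. The spaces $M_p$ are orthogonal to one another, to $H$, and to all the $e_{\tilde p}$. Let $\epsilon_p$ act by $-1$ on $M_p$ and by $1$ on $M_p^\perp$. By \eqref{eq:action}, $\sigma_p^*$ is the product of $\epsilon_p$ and the reflection $x\mapsto x+2(x\cdot e_p)e_p$. It follows that $s_j^*$ is the product of $\epsilon_{p_j'}$ and the reflection
\[
x\longmapsto x+2(x\cdot u_j)u_j,\qquad\text{where } u_j=e_{p_j'}+2e_{p_j}.
\]
Here $u_j^2=-1$, $u_j\cdot H=3$, and $u_i\cdot u_j=9$ for $i\neq j$. Let $U$ be the span of $u_1,u_2,u_3$. On $H+U$ the map $s_j^*$ acts as this reflection. On $U^\perp$ it acts as $\epsilon_{p_j'}$, so the elements of $W$ that act trivially on $U^\perp$ are exactly those of $W_0$.

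The action of $W$ is faithful. Indeed, for $i\ne j$ the class $u_i+u_j$ has square $16$ and positive degree. By the Hodge index theorem, $x\cdot(u_i+u_j)>0$ for every $x$ in the orbit of $H$. So $x\cdot u_i<0$ implies $x\cdot u_j>0$, and hence $s_j^*x\cdot u_j<0$. By induction, a nonempty reduced word sends $H$ to a class that is negative on some $u_j$, and this class is not $H$.

Choose line bundles $L_1,\dots,L_l$ whose classes span $U^\perp$. Every element of $W_0$ fixes $c$ and preserves each $L_i$. Conversely, let $g\in\Aut(S)$ have these properties. Then $g^*$ is an isometry that is trivial on $U^\perp$, so $g^*H\in H+U$. To conclude we use a form of Noether's inequality.

\begin{lemma}
If $x\in H+U$ is nef, $x^2=1$ and $x\neq H$, then $s_j^*x\cdot H<x\cdot H$ for some $j$.
\end{lemma}

\begin{proof}
Write $x=H+\sum c_ju_j$. Then $c_j=x\cdot E_{p_j'}\geq0$, and the $c_j$ are not all zero. From
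\[
0=x^2-H^2=\sum_jc_j\,(u_j\cdot x+3)
\]
we get $u_j\cdot x<0$ for some $j$. For this $j$ we have $s_j^*x\cdot H=x\cdot H+6\,(x\cdot u_j)<x\cdot H$.
\end{proof}

The degrees $(gw)^*H\cdot H$, for $w\in W$, are positive integers. Choosing $w$ to minimize the degree, the lemma gives $(gw)^*H=H$. So $gw$ comes from a projective transformation that permutes the $30$ points. This transformation preserves the cubic $C$ and fixes $c$, so it is the identity by the choice of $c$. Thus $g\in W$, and $g\in W_0$ because it acts trivially on $U^\perp$. This proves (d) and completes the proof of Theorem \ref{thm:Surface}.

\begin{thebibliography}{BBMS}
\small
\bibitem[Ag]{Ag} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. 18 (2013), 1045--1087.
\bibitem[BL]{BL} H. Bass and A. Lubotzky, \emph{Nonarithmetic superrigid groups: counterexamples to Platonov's conjecture}, Ann. of Math. 151 (2000), 1151--1173.
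\bibitem[BBMS]{BBMS} G. Baumslag, M. Bridson, C. Miller and H. Short, \emph{Fibre products, non-positive curvature, and decision problems}, Comment. Math. Helv. 75 (2000), 457--477.
\bibitem[Bl]{Bl} J. Blanc, \emph{On the inertia group of elliptic curves in the Cremona group of the plane}, Michigan Math. J. 56 (2008), 315--330.
\bibitem[BB]{BB} J. Blanc and M. Brion, \emph{Abelian varieties as automorphism groups of smooth projective varieties in arbitrary characteristics}, arXiv:2102.02459.
\bibitem[BHC]{BHC} A. Borel and Harish-Chandra, \emph{Arithmetic subgroups of algebraic groups}, Ann. of Math. 75 (1962), 485--535.
\bibitem[Bd]{Bd} M. Bridson, \emph{Decision problems and profinite completions of groups}, J. Algebra 326 (2011), 59--73.
\bibitem[BG]{BG} M. Bridson and F. Grunewald, \emph{Grothendieck's problems concerning profinite completions and representations of groups}, Ann. of Math. 160 (2004), 359--373.
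\bibitem[Br]{Br} M. Brion, \emph{Automorphism groups of almost homogeneous varieties}, arXiv:1810.09115.
\bibitem[Bro]{Bro} R. Brody, \emph{Compact manifolds and hyperbolicity}, Trans. Amer. Math. Soc. 235 (1978), 213--219.
\bibitem[BrG]{BrG} R. Brody and M. Green, \emph{A family of smooth hyperbolic hypersurfaces in $\PP_3$}, Duke Math. J. 44 (1977), 873--874.
\bibitem[DO]{DO} T.-C. Dinh and K. Oguiso, \emph{A surface with discrete and nonfinitely generated automorphism group}, Duke Math. J. 168 (2019), 941--966.
\bibitem[DOYZ]{DOYZ} T.-C. Dinh, K. Oguiso, X. Yu and Q. Zhou, \emph{A rational surface with discrete and non-finitely generated automorphism group}, arXiv:2609.40045.
\bibitem[Fl]{Fl} M. Florence, \emph{Realisation of linear algebraic groups as automorphism groups}, arXiv:2311.04118.
\bibitem[Gr]{Gr} A. Grothendieck, \emph{Repr\'esentations lin\'eaires et compactification profinie des groupes discrets}, Manuscripta Math. 2 (1970), 375--396.
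\bibitem[HW]{HW} F. Haglund and D. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. 17 (2008), 1551--1620.
\bibitem[Hi]{Hi} G. Higman, \emph{Subgroups of finitely presented groups}, Proc. Roy. Soc. London Ser. A 262 (1961), 455--475.
\bibitem[Ko]{Ko} J. Koll\'ar, \emph{Lectures on resolution of singularities}, Ann. of Math. Studies 166, Princeton, 2007.
\bibitem[Le]{Le} J. Lesieutre, \emph{A projective variety with discrete, non-finitely generated automorphism group}, Invent. Math. 212 (2018), 189--211.
\bibitem[LM]{LM} D. Lombardo and A. Maffei, \emph{Abelian varieties as automorphism groups of smooth projective varieties}, arXiv:1801.02040.
\bibitem[MM]{MM} H. Matsumura and P. Monsky, \emph{On the automorphisms of hypersurfaces}, J. Math. Kyoto Univ. 3 (1963/64), 347--361.
\bibitem[Mi]{Mi} K. Mihailova, \emph{The occurrence problem for direct products of groups}, Dokl. Akad. Nauk SSSR 119 (1958), 1103--1105.
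\bibitem[PT]{PT} V. Platonov and O. Tavgen', \emph{Grothendieck's problem on profinite completions and representations of groups}, K-Theory 4 (1990), 89--101.
\bibitem[Po]{Po} B. Poonen, \emph{Automorphisms mapping a point into a subvariety}, J. Algebraic Geom. 20 (2011), 785--794.
\bibitem[Ri]{Ri} E. Rips, \emph{Subgroups of small cancellation groups}, Bull. London Math. Soc. 14 (1982), 45--47.
\bibitem[Tr]{Tr} T. T. Truong, \emph{Bounded birationality and isomorphism problems are computable}, arXiv:1801.00901.
\bibitem[Wi]{Wi} D. Wise, \emph{Cubulating small cancellation groups}, Geom. Funct. Anal. 14 (2004), 150--214.
\bibitem[Ya]{Ya} T. Yasuda, \emph{The isomorphism problem of projective schemes and related algorithmic problems}, arXiv:2107.09277.
\end{thebibliography}

\end{document}
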